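\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tZ}{\widetilde{Z}}

\title{Classifying the Banach spaces that admit a union theorem or a Kirszbraun theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an infinite-dimensional Banach space $Z$, we ask whether a union of two finite metric spaces that embed well into $Z$ must itself embed well into $Z$. We prove that this holds exactly when $Z$ is isomorphic to a Hilbert space or contains almost isometric copies of all finite metric spaces. We also show that Lipschitz maps from finite subsets of $Z$ to $Z$ extend with bounded loss exactly when $Z$ is isomorphic to a Hilbert space or is an $\mathcal L_\infty$ space. Finally, we construct a union of two nearly $\ell_1$ metric spaces that embeds into no Banach space of finite cotype. The main tool is an equivariant embedding lemma, applied to a glued space whose seam is sheared along the orbits.
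\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we determine the Banach spaces in which bilipschitz embeddings can be glued together, as well as those in which Lipschitz maps can be extended. For each problem, Hilbert space is the only solution of finite cotype. Our method comes from the work of Blum-Smith, Derksen, Mixon, Qaddura, and Vose on orbit spaces~\cite{BDMQV}. We explain the two problems in Section~\ref{sec.motivation}, survey what was known in Section~\ref{sec.related}, and state our theorems in Section~\ref{sec.results}.

\subsection{Motivation}\label{sec.motivation}

A natural way to embed a complicated metric space is to cut it into simple pieces, embed each piece, and reassemble. We measure the cost as follows. All Banach spaces are real.

\begin{definition}
For a metric space $M$ and a Banach space $Z$, the \textbf{$Z$-distortion} $c_Z(M)\in[1,\infty]$ is the infimum of $D\geq1$ for which some $f\colon M\to Z$ satisfies
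\[
d(x,x')\leq\|f(x)-f(x')\|\leq D\cdot d(x,x')\qquad\forall x,x'\in M.
\]
\end{definition}

When the target is Hilbert space, reassembly is always possible. The \emph{union theorem} of Makarychev and Makarychev~\cite{MM} states that every metric space $M=A\cup B$ satisfies
\begin{equation}\label{eq.MM}
c_{\ell_2}(M)\leq 7\,c_{\ell_2}(A)\,c_{\ell_2}(B)+2\,c_{\ell_2}(A)+2\,c_{\ell_2}(B).
\end{equation}
They point out that their proof uses Euclidean geometry only once, to invoke Kirszbraun's extension theorem~\cite{Kirszbraun}. This leads to two questions. Which Banach spaces admit a union theorem? And which admit a Kirszbraun theorem, if the Lipschitz constant may grow by a fixed factor?

Each question has a degenerate source of examples. A space with no finite cotype contains every finite metric space almost isometrically, so there is nothing to glue. In an $\mathcal L_\infty$ space, every finite-dimensional subspace lies in a uniformly isomorphic copy of some $\ell_\infty^m$, so maps can be extended one coordinate at a time. The problem is whether there are any other examples.

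\subsection{Related work}\label{sec.related}

\subsubsection{Unions of embeddable spaces}

Mendel and Naor~\cite{MN} proved a union theorem for ultrametrics, and they asked whether $c_{L_1}(A\cup B)$ is bounded by a function of $c_{L_1}(A)$ and $c_{L_1}(B)$. The question for $\ell_p$ is raised in~\cite{MM}, where the distortion of a union in a general normed target is also bounded in terms of Lipschitz extension constants. Ostrovskii and Randrianantoanina~\cite{OR22} showed that the natural candidate counterexamples, the twisted unions of~\cite{JLS,NR}, do embed into $L_1$ under mild assumptions. They also obtained a lower bound of $3$ for unions in $L_p$.

More recently, Karamanlis and Kravaris~\cite{KK} showed that a union of two non-universal metric spaces is non-universal, and they record the $L_1$ problem as open. Chakarov, Mahabadi, Makarychev, and Vakilian~\cite{CMMV} embed a union of $k$ Euclidean sets into $\ell_2$ with distortion $O(k^{1.128}\log k)$. None of these works exhibits an infinite-dimensional Banach space in which the union theorem fails.

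\subsubsection{Lipschitz extension}

Lipschitz maps from subsets of $L_p$ into $L_q$ extend with bounded loss when $1<q\leq2\leq p<\infty$~\cite{Ball,NPSS}, and a recent preprint~\cite{OpenAI} gives extension from Hilbert space into $\ell_1$. In the other direction, extension from $L_p$ into $\ell_2$ fails for $p<2$~\cite{JL}, and extension from $\ell_2$ into $L_q$ fails for $2<q<\infty$~\cite{Naor}.

The closest result we know for a general space is linear. Castillo and Plichko~\cite{CP} showed that if operators from finite-dimensional subspaces of $Z$ into $Z$ extend with bounded loss, then $Z$ is either an $\mathcal L_\infty$ space or \emph{near-Hilbert}, meaning it has type $2-\eta$ and cotype $2+\eta$ for every $\eta>0$. There are many near-Hilbert spaces besides Hilbert space, including the $2$-convexified Tsirelson space and all other weak Hilbert spaces~\cite{Pisier88}. Such a space does not contain the spaces $\ell_p^n$ uniformly for any $p\neq2$, so counterexamples in $L_p$ do not reach it.

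\subsubsection{Equivariant embeddings and glued spaces}

The first equivariant embedding lemma of~\cite[Section~2.1]{BDMQV} makes an embedding $f$ equivariant under a compact group by passing to the $L_2$-valued map $x\mapsto(f(gx))_g$. The quotient--orbit embeddings of~\cite[Section~2.3]{BDMQV} combine an embedding of an orbit space with a map along the orbits, and they are applied there to two copies of a space glued along a closed subset.

We use these ideas to obtain lower bounds. We build a space whose orbit space is such a glued space, and we show that any equivariant embedding of it contains the solution to an extension problem.

Several other ideas are borrowed. Averaging over an abelian group goes back to~\cite{Lindenstrauss,AMM}, and linearizing into a vector-valued function space appears in~\cite{GNS}. In~\cite{MM}, two Euclidean spaces are glued along a bilipschitz map in order to deduce an ``external'' extension theorem from~\eqref{eq.MM}. Restricting a H\"older map to a net to obtain a map that does not extend is the strategy of~\cite{JL,Naor}.

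\subsection{Summary of results}\label{sec.results}

Write $L_2(Z):=L_2([0,1];Z)$. Our first result classifies the targets that admit a union theorem.

\begin{theorem}\label{thm.union}
For an infinite-dimensional Banach space $Z$, the following are equivalent:
\begin{itemize}
\item[(a)] $Z$ is isomorphic to a Hilbert space or has no finite cotype.
\item[(b)] For every $C\geq1$, there is $D<\infty$ such that $c_Z(M)\leq D$ for every finite metric space $M=A\cup B$ with $c_Z(A),c_Z(B)\leq C$.
\item[(c)] There are $\varepsilon>0$ and $D<\infty$ such that $c_{L_2(Z)}(M)\leq D$ for every finite metric space $M=A\cup B$ with $c_Z(A),c_Z(B)\leq1+\varepsilon$.
\end{itemize}
\end{theorem}

Thus the union theorem fails in every non-Hilbertian space of finite cotype, however close to Hilbert space it is. By (c), it does not help to assume almost isometric pieces or to enlarge the target to $Z\oplus Z\oplus\RR$. The classical spaces $L_p$ and the Schatten classes $S_p$ with $1\leq p<\infty$ and $p\neq2$ are special cases.

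Our second result is an isomorphic converse to Kirszbraun's theorem.

\begin{theorem}\label{thm.kirszbraun}
For an infinite-dimensional Banach space $Z$, the following are equivalent:
\begin{itemize}
\item[(a)] $Z$ is isomorphic to a Hilbert space or is an $\mathcal L_\infty$ space.
\item[(b)] There is $L_0<\infty$ such that for all finite sets $N\subseteq M\subseteq Z$, every $1$-Lipschitz map $N\to Z$ has an $L_0$-Lipschitz extension $M\to Z$.
\end{itemize}
\end{theorem}

For the question of Mendel and Naor, one may hope to rescue the union theorem by allowing a target much larger than $L_1$. Our third result rules out every non-universal target at once.

\begin{theorem}\label{thm.l1}
For every $\varepsilon>0$, there is a locally finite metric space $M=A\cup B$ with $c_{\ell_1}(A),c_{\ell_1}(B)\leq1+\varepsilon$ such that $c_Z(M)=\infty$ for every Banach space $Z$ of finite cotype.
\end{theorem}

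In Section~\ref{sec.tools}, we reduce both classifications to a single \emph{outer extension property}. In Section~\ref{sec.obstructions}, we show that a space of finite cotype with this property is Hilbertian, using the four test maps in Table~\ref{table}. Section~\ref{sec.applications} then proves the three theorems. The results we quote are stated in Appendix~\ref{app.previous}.

\begin{table}[t]
\begin{center}
\begin{tabular}{|llll|}
\hline
test map & direction & property it forces & reference\\
\hline\hline
restricted quotient map & $\ell_1\to\ell_2$ & $K$-convexity & Prop.~\ref{prop.Kconvex}\\
square root of a duality pairing & $Z\to\ell_2$ & type $2$ & Prop.~\ref{prop.type}\\
linear map on a discrete cube & $\ell_2\to Z$ & superreflexivity & Prop.~\ref{prop.super}\\
proximal map & $\ell_2\to Z$ & cotype $2$ & Prop.~\ref{prop.cotype}\\
\hline
\end{tabular}
\caption{Obstructions to outer extension. Each row relies on the rows above it.\label{table}}
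\end{center}
\end{table}

\section{Toolbox of reductions}\label{sec.tools}

For a Banach space $Z$, let $\tZ$ denote the ultrapower of $L_2(Z)$ along a fixed free ultrafilter on $\mathbb N$. Then $\tZ$ is finitely representable in $L_2(Z)$, and it contains an isometric copy of every separable space that is finitely representable in $L_2(Z)$~\cite{Heinrich}. It also contains $Z$, and it has the same type and cotype as $Z$. Since $L_2(L_2(Z))$ is isometric to $L_2(Z)$, replacing $Z$ with $L_2(Z)$ does not change $\tZ$.

\subsection{An equivariant embedding lemma for vector groups}

In this section, we adapt the first equivariant embedding lemma of~\cite{BDMQV} to a noncompact group. By smoothing before we average, we arrange for the group to act on the target by translations.

\begin{lemma}\label{lem.equivariant}
Let a finite-dimensional normed space $Y$ act isometrically on a separable metric space $X$, written $(x,y)\mapsto x+y$. Suppose there are $0<\alpha\leq\beta$ with
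\[
\alpha\|y\|\leq d(x,x+y)\leq\beta\|y\|\qquad\forall x\in X,\ y\in Y,
\]
and suppose $c_Z(M)\leq D$ for every finite $M\subseteq X$. Then there exist a $D$-Lipschitz map $F\colon X\to\tZ$ and a linear map $S\colon Y\to\tZ$ such that for all $x\in X$ and $y\in Y$,
\begin{itemize}
\item[(a)] $F(x+y)=F(x)+Sy$, and
\item[(b)] $\alpha\|y\|\leq\|Sy\|\leq\beta D\|y\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x_0\in X$. Take an ultralimit of embeddings of increasing finite subsets with dense union, each sending $x_0$ to $0$, and extend by continuity. This gives a noncontracting $D$-Lipschitz map $f\colon X\to Z_1$, where $Z_1$ is an ultrapower of $Z$.

Let $\rho$ be a smooth probability density supported in the unit ball of $Y$. For $t\in\mathbb N$, put
\[
f_t(x):=\int_Y f(x+tz)\rho(z)\,dz.
\]
Then $f_t$ is $D$-Lipschitz and $\|f_t(x)-f(x)\|\leq\beta Dt$. Moreover, $f_t$ is smooth along each orbit, with derivative
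\[
\partial_yf_t(x)=-\frac1t\int_Yf(x+tz)\,\partial_y\rho(z)\,dz.
\]
Consequently, for a constant $C$ that does not depend on $t$,
\begin{equation}\label{eq.derivative}
\|\partial_yf_t(x)\|\leq\beta D\|y\|,
\qquad
\|\partial_yf_t(x)-\partial_yf_t(x')\|\leq\frac{C}{t}\,\|y\|\,d(x,x').
\end{equation}
Let $\mu_t$ be the uniform probability measure on the ball of radius $t^3$ in $Y$. Define maps $F_t$ on $X$ and $S_t$ on $Y$, with values in $L_2(\mu_t;Z_1)$, by
\[
F_t(x)(z):=f_t(x+z)-f_t(x_0+z),
\qquad
(S_ty)(z):=\partial_yf_t(x_0+z).
\]
Then $F_t$ is $D$-Lipschitz, $F_t(x_0)=0$, and $S_t$ is linear with $\|S_t\|\leq\beta D$. Let $F$ and $S$ be the induced maps into the ultraproduct of these spaces.

For (a), the value of $F_t(x+y)-F_t(x)-S_ty$ at $z$ is
\[
\int_0^1\big(\partial_yf_t(x+z+sy)-\partial_yf_t(x_0+z)\big)\,ds.
\]
By~\eqref{eq.derivative}, its norm is at most $C\|y\|(d(x,x_0)+\beta\|y\|)/t$, which tends to $0$ uniformly in $z$.

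For (b), only the lower bound remains. Fix $y$. Every $z\in Y$ satisfies
\[
\frac1{t^2}\int_0^{t^2}\|\partial_yf_t(x_0+z+sy)\|\,ds
\geq\frac{\|f_t(x_0+z+t^2y)-f_t(x_0+z)\|}{t^2}
\geq\alpha\|y\|-\frac{2\beta D}{t}.
\]
Integrate with respect to $\mu_t$. For $0\leq s\leq t^2$, the translate of $\mu_t$ by $sy$ is within $O(1/t)$ of $\mu_t$ in total variation, and the integrand is bounded by~\eqref{eq.derivative}. Hence
\[
\|S_ty\|_{L_2(\mu_t;Z_1)}\geq\int\|\partial_yf_t(x_0+z)\|\,d\mu_t(z)\geq\alpha\|y\|-O(1/t).
\]

Finally, approximation by simple functions shows that each $L_2(\mu_t;Z_1)$ is finitely representable in $L_2(Z)$, and hence so is their ultraproduct. The closed span of $F(X)$ is separable and contains $S(Y)$, so we may regard it as a subspace of $\tZ$.
\end{proof}

\subsection{Sheared glued spaces}\label{sec.shear}

In this section, we associate with each Lipschitz map a union of two normed spaces. An embedding of this union yields an extension of the map in the following weak sense.

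\begin{definition}
Let $V$ and $Y$ be finite-dimensional normed spaces, let $N\subseteq V$ be closed and nonempty, and let $h\colon N\to Y$ be $1$-Lipschitz. An \textbf{$L$-outer extension} of $h$ in a Banach space $\mathcal Z$ consists of a linear map $S\colon Y\to\mathcal Z$ and an $L$-Lipschitz map $H\colon V\to\mathcal Z$ such that
\[
\|y\|\leq\|Sy\|\leq L\|y\|\quad\forall y\in Y,
\qquad\qquad
H|_N=S\circ h.
\]
\end{definition}

Fix such an $h$ and $\varepsilon\in(0,1]$, and put $\delta:=\varepsilon/20$. Let $W$ be the vector space $V\oplus Y$ with any norm satisfying
\begin{equation}\label{eq.W}
\|w\|_{V\oplus_2Y}\leq\|w\|_W\leq20\|w\|_{V\oplus_2Y}.
\end{equation}
Define the \textbf{shear} $\sigma\colon N\times Y\to N\times Y$ by
\[
\sigma(a,y):=\big(a,\,y+\delta h(a)\big).
\]
By~\eqref{eq.W}, both $\sigma$ and $\sigma^{-1}$ are $(1+\varepsilon)$-Lipschitz. Take two copies $W_0$ and $W_1$ of $W$, and write $w_i$ for the copy of $w$ in $W_i$. The \textbf{sheared glued space} $X(h)$ is obtained by identifying $w_0$ with $(\sigma w)_1$ for each $w$ in the \emph{seam} $N\times Y$. The distance between two points is the infimal length of a chain joining them, where each step lies in one of the two copies and is measured by $\|\cdot\|_W$.

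\begin{theorem}\label{thm.shear}
The space $X(h)$ is a metric space, and the following hold:
\begin{itemize}
\item[(a)] For $i\in\{0,1\}$ and $w,w'\in W$, we have $\frac{1}{1+\varepsilon}\|w-w'\|_W\leq d(w_i,w_i')\leq\|w-w'\|_W$.
\item[(b)] If $Z$ is a Banach space with $c_Z(M)\leq D$ for every finite $M\subseteq X(h)$, then $h$ has a $(1600D/\varepsilon)$-outer extension in $\tZ$.
\end{itemize}
\end{theorem}

\begin{proof}
For (a), the upper bound is immediate. Consider a chain from $w_0$ to $w'_0$. Each maximal run of steps in $W_1$ goes from $(\sigma s)_1$ to $(\sigma s')_1$ for some points $s,s'$ of the seam, so its length is at least $\|s-s'\|_W/(1+\varepsilon)$. Replacing each such run by a single step in $W_0$ gives the lower bound. The case $i=1$ is symmetric. Since the seam is closed, a point off the seam has positive distance from the other copy, and so $d$ is a metric.

For (b), translation by $Y$ commutes with $\sigma$, so $Y$ acts isometrically on $X(h)$. By (a) and~\eqref{eq.W}, Lemma~\ref{lem.equivariant} applies with $\alpha=1/2$ and $\beta=20$. Let $F$ and $S$ be the resulting maps, and put
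\[
H(v):=F\big((v,0)_0\big)-F\big((v,0)_1\big).
\]
Then $H$ is $40D$-Lipschitz on $V$. For $a\in N$, we have $(a,0)_0=(a,0)_1+\delta h(a)$ in $X(h)$, and so equivariance gives $H(a)=\delta Sh(a)$. Thus $(2S,\,2H/\delta)$ is the desired outer extension.
\end{proof}

The orbit space $X(h)/Y$ consists of two copies of $W/Y$ glued along the image of $N$, and it does not depend on $h$. Each orbit is a bilipschitz copy of $Y$. The map $h$ is therefore visible only in the way the orbits are attached to one another.

\subsection{The outer extension property}\label{sec.OEP}

For the rest of this section, $Z$ is infinite dimensional.

\begin{definition}
A pair $(V,Y)$ of finite-dimensional normed spaces is \textbf{admissible} if $V\oplus_2Y$ is $20$-isomorphic to a subspace of $Z$. We say $Z$ has the \textbf{outer extension property} with constant $L$ if for every admissible pair $(V,Y)$, every $1$-Lipschitz map from a nonempty closed subset of $V$ to $Y$ has an $L$-outer extension in $\tZ$.
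\end{definition}

All of the pairs we use are admissible by the following observation.

\begin{lemma}\label{lem.admissible}
If a finite-dimensional space $E$ is $2$-isomorphic to a subspace of $Z$, then $E\oplus_2\ell_2^k$ is $20$-isomorphic to a subspace of $Z$ for every $k$.
\end{lemma}

\begin{proof}
It suffices to obtain the constant $10$ when $E\subseteq Z$. Choose finitely many norm-one functionals on $Z$ that compute the norm on $E$ to within a factor of $2$, and let $Z_0$ be their common kernel. For $e\in E$ and $z\in Z_0$, we have $\|e\|\leq2\|e+z\|$ and hence $\|z\|\leq3\|e+z\|$. Dvoretzky's theorem gives $J\colon\ell_2^k\to Z_0$ with $|x|\leq\|Jx\|\leq2|x|$. Then $(e,x)\mapsto e+Jx$ has distortion at most $\sqrt5\cdot\sqrt{13}<10$.
\end{proof}

\begin{proposition}\label{prop.reduction}
Each of Theorem~\ref{thm.union}(c) and Theorem~\ref{thm.kirszbraun}(b) implies that $Z$ has the outer extension property.
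\end{proposition}

\begin{proof}
Let $(V,Y)$ be admissible, and let $h\colon N\to Y$ be $1$-Lipschitz. Choose a norm satisfying~\eqref{eq.W} for which $W$ is isometric to a subspace of $Z$.

Assume Theorem~\ref{thm.union}(c), with $\varepsilon\leq1$. By Theorem~\ref{thm.shear}(a), every finite subset of $X(h)$ is a union of two sets of $Z$-distortion at most $1+\varepsilon$. Now apply Theorem~\ref{thm.shear}(b) with $L_2(Z)$ in place of $Z$.

Assume instead Theorem~\ref{thm.kirszbraun}(b), and let $S$ be the inclusion $Y\to W\subseteq Z$. Fix $a_0\in N$. Choose increasing finite sets $M_j\subseteq V$ containing $a_0$, whose union is dense in $V$ and meets $N$ in a dense subset of $N$. Viewing $V$ inside $W\subseteq Z$, we may extend $Sh|_{N\cap M_j}$ to a $400L_0$-Lipschitz map $M_j\to Z$. The ultralimit of these maps extends by continuity to the required map $H\colon V\to\tZ$.
\end{proof}

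Most of our test maps are Lipschitz only at large distances, so we record an approximate form of the property.

\begin{lemma}\label{lem.coarse}
Suppose $Z$ has the outer extension property with constant $L$. Let $(V,Y)$ be admissible, let $\Omega\subseteq V$ be nonempty, let $r>0$, and suppose $h\colon\Omega\to Y$ satisfies
\begin{equation}\label{eq.coarse}
\|h(a)-h(b)\|\leq\|a-b\|+r\qquad\forall a,b\in\Omega.
\end{equation}
Then there exist a linear map $S\colon Y\to\tZ$ with $\|y\|\leq\|Sy\|\leq L\|y\|$ and a $2L$-Lipschitz map $H\colon V\to\tZ$ such that $\|H(a)-Sh(a)\|\leq4Lr$ for all $a\in\Omega$.
\end{lemma}

\begin{proof}
Let $N$ be a maximal $r$-separated subset of $\Omega$. Then $N$ is closed and $h|_N$ is $2$-Lipschitz. An outer extension of $\frac12h|_N$ gives $S$ and a $2L$-Lipschitz map $H$ that agrees with $Sh$ on $N$. Each $a\in\Omega$ is within $r$ of some $b\in N$, and so
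\[
\|H(a)-Sh(a)\|\leq\|H(a)-H(b)\|+L\|h(b)-h(a)\|\leq4Lr.\qedhere
\]
\end{proof}

\section{Portfolio of obstructions}\label{sec.obstructions}

In this part, we prove the following.

\begin{theorem}\label{thm.core}
An infinite-dimensional Banach space with finite cotype and the outer extension property is isomorphic to a Hilbert space.
\end{theorem}

Throughout, $Z$ satisfies these hypotheses, with cotype $q\in[2,\infty)$ and outer extension constant $L$. By Kwapie\'n's theorem (Proposition~\ref{prop.kwapien}), it suffices to show that $Z$ has type $2$ and cotype $2$.

We write $|\cdot|$ for the Euclidean norm, $\gamma$ for the standard Gaussian measure on $\RR^n$, and $g$ for a random vector with law $\gamma$. For a linear map $u$ on $\ell_2^n$, put $\ell(u):=(\EE\|ug\|^2)^{1/2}$, and let $\pi_s(u)$ denote its $s$-summing norm. The \textbf{linear part} of a vector-valued function $\Psi\in L_2(\gamma)$ is the linear map
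\[
\lin(\Psi)\,x:=\EE\big[\langle g,x\rangle\,\Psi(g)\big].
\]

\subsection{$K$-convexity}

We start with a sequence of maps that cannot be extended in any space of finite cotype. Given $n$, choose $m$ and a linear map $\iota\colon\ell_2^n\to\ell_\infty^m$ with $|y|\leq\|\iota y\|\leq2|y|$. Let $\varpi\colon\ell_1^{2^m}\to\ell_\infty^m$ be the linear map that sends the standard basis onto $\{\pm1\}^m$, so that $\varpi$ maps the unit ball onto the unit ball. Put
\[
N_n:=\varpi^{-1}(\iota\ell_2^n),\qquad h_n:=\iota^{-1}\varpi|_{N_n}\colon N_n\to\ell_2^n.
\]
Then $h_n$ is linear and $1$-Lipschitz.

\begin{lemma}\label{lem.l1}
If $\mathcal Z$ has finite cotype, then there is $c>0$ such that for every $n$, any $L$-outer extension of $h_n$ in $\mathcal Z$ has $L\geq c\sqrt n$.
\end{lemma}

\begin{proof}
Let $(S,H)$ be an $L$-outer extension. By Proposition~\ref{prop.linearization}, there is a linear map $\bar H\colon\ell_1^{2^m}\to\mathcal Z^{**}$ of norm at most $L$ that agrees with $Sh_n$ on $N_n$. It vanishes on $\ker\varpi\subseteq N_n$, so $\bar H=R\varpi$ for some $R\colon\ell_\infty^m\to\mathcal Z^{**}$ with $\|R\|\leq L$ and $R\iota=S$.

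Since $\mathcal Z^{**}$ has finite cotype, Proposition~\ref{prop.maurey} gives $s\geq2$ and $C$, depending only on $\mathcal Z$, such that $\pi_s(S)\leq2\pi_s(R)\leq2CL$. Therefore
\[
\sqrt n\leq(\EE\|Sg\|^s)^{1/s}\leq\pi_s(S)\sup_{|y|\leq1}\big(\EE|\langle g,y\rangle|^s\big)^{1/s}\leq2CL\sqrt s.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop.Kconvex}
The spaces $Z$ and $\tZ$ are $K$-convex.
\end{proposition}

\begin{proof}
If $Z$ contained a $2$-isomorphic copy of $\ell_1^k$ for every $k$, then every pair $(\ell_1^k,\ell_2^n)$ would be admissible by Lemma~\ref{lem.admissible}. Every $h_n$ would then have an $L$-outer extension in $\tZ$, contradicting Lemma~\ref{lem.l1}. By Proposition~\ref{prop.pisier}, it follows that $Z$ has type greater than $1$. Hence so does $\tZ$, and both spaces are $K$-convex.
\end{proof}

From now on, $K\geq1$ denotes the $K$-convexity constant of $\tZ$. In particular,
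\begin{equation}\label{eq.K}
\ell(\lin\Psi)\leq K\|\Psi\|_{L_2(\gamma;\tZ)}.
\end{equation}

\subsection{Type 2}

The embedding $S$ in an outer extension is beyond our control. When $Y$ is Euclidean, we can remove it by extending all rotations of a map simultaneously.

\begin{lemma}\label{lem.hilbert target}
There is $L'<\infty$ with the following property. Let $E\subseteq Z$ be a finite-dimensional subspace, let $\Omega\subseteq E$ be nonempty, and let $h\colon\Omega\to\ell_2^k$ be a bounded map satisfying~\eqref{eq.coarse}. Then there is an $L'$-Lipschitz map $G\colon E\to\ell_2^k$ with $|G-h|\leq L'r$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $\Lambda$ and $m=m(k)$ be given by Proposition~\ref{prop.pisier} for $\tZ$, and take $R>\sup|h|$. View each linear isometry $U\colon\ell_2^k\to\ell_2^m$ as a point of $\ell_2^{km}$ with the Hilbert--Schmidt norm. On the set of all pairs $(a,RU)$ with $a\in\Omega$, define
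\[
h'(a,RU):=\tfrac12Uh(a).
\]
Since $|Uh(a)-U'h(a')|\leq\|a-a'\|+R\|U-U'\|_{\HS}+r$, the map $h'$ satisfies~\eqref{eq.coarse} for the admissible pair $(E\oplus_2\ell_2^{km},\ell_2^m)$. Let $S$ and $H$ be given by Lemma~\ref{lem.coarse}.

By our choice of $m$, there is an isometry $U$ and a projection $P$ of $\tZ$ onto $SU\ell_2^k$ with $\|P\|\leq\Lambda$. The inverse of $SU$ has norm at most $1$ on this subspace. Thus
\[
G(a):=2(SU)^{-1}PH(a,RU)
\]
has the desired properties with $L':=8\Lambda L$.
\end{proof}

\begin{proposition}\label{prop.type}
The space $Z$ has type $2$.
\end{proposition}

\begin{proof}
Take $z_1,\ldots,z_n\in Z$ with $\sum_i\|z_i\|^2=1$, let $E$ be their span, and put $\zeta x:=\sum_ix_iz_i$. Since Gaussian averages dominate Rademacher averages up to a constant, it suffices to bound $T:=\ell(\zeta)$.

We first construct a quadratic form by duality. Choose $\phi\in L_2(\gamma;E^*)$ of norm $1$ with $\EE\langle\phi(g),\zeta g\rangle=T$, and put $v:=\lin(\phi)\colon\ell_2^n\to E^*$. The Gaussian projection on $L_2(\gamma;E^*)$ is the adjoint of the one on $L_2(\gamma;E)$, so $\ell(v)\leq K$. The matrix $Q:=\zeta^*v$ has trace $T$. Composing $v$ with an orthogonal matrix does not change $\ell(v)$. By polar decomposition, we may therefore assume that $Q$ is positive semidefinite with $\tau:=\Tr Q\geq T$.

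Next, consider the symmetric set $\Gamma:=\{x:\|vx\|\leq10K,\ |x|\leq10\sqrt n\}$. For $x,x'\in\Gamma$,
\[
|Q^{1/2}(x-x')|^2=\langle v(x-x'),\zeta(x-x')\rangle\leq20K\|\zeta x-\zeta x'\|\leq\big(\|\zeta x-\zeta x'\|+5K\big)^2.
\]
The first inequality shows that $h(\zeta x):=Q^{1/2}x$ is well defined on $\zeta(\Gamma)$, and the second gives~\eqref{eq.coarse} with $r=5K$. Let $G$ be given by Lemma~\ref{lem.hilbert target}, and put $\Phi:=G\circ\zeta$. Since $|\partial_i\Phi|\leq L'\|z_i\|$ almost everywhere, the Gaussian Poincar\'e inequality gives
\[
\EE|\Phi(g)-\Phi(-g)|^2\leq4\,\EE|\Phi(g)-\EE\Phi(g)|^2\leq4L'^2.
\]
By Markov's inequality, the event
\[
g\in\Gamma\qquad\text{and}\qquad|\Phi(g)-\Phi(-g)|\leq20L'
\]
has probability at least $97/100$. Meanwhile, $|Q^{1/2}g|^2$ has mean $\tau$ and second moment at most $3\tau^2$. By the Paley--Zygmund inequality, it is at least $\tau/2$ with probability at least $1/12$. Some point $x$ therefore lies in both events, and
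\[
\sqrt{2T}\leq2|Q^{1/2}x|=|h(\zeta x)-h(-\zeta x)|\leq20L'+2L'r\leq30KL'.\qedhere
\]
\end{proof}

\subsection{Superreflexivity}

Our test map for cotype $2$ requires a uniformly convex norm, and we now show that one exists. The first half of the proof is in the spirit of Johnson's theorem that weak Hilbert spaces are reflexive; see~\cite{Pisier88}.

\begin{proposition}\label{prop.super}
The space $Z$ is superreflexive.
\end{proposition}

\begin{proof}
Suppose not, and let $(e_i)$ be the basis in Proposition~\ref{prop.ESA}. Its span has type $2$ and cotype $q$. Put $d_i:=e_{2i-1}-e_{2i}$, scaled so that $\|d_i\|=1$, and put $\varphi(j):=\|d_1+\cdots+d_j\|$. By Proposition~\ref{prop.ESA}(i)--(ii), deleting terms from $\sum_ia_id_i$ does not increase its norm. Hence $\varphi$ is nondecreasing, and for every finite set $I$ and every choice of signs,
\begin{equation}\label{eq.signs}
\tfrac12\varphi(|I|)\leq\Big\|\sum_{i\in I}\pm d_i\Big\|\leq2\varphi(|I|).
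\end{equation}
We claim that $\varphi(j)=o(\sqrt j)$.

Assuming the claim, put $\lambda:=2L+1$ and choose $r>0$ such that $4\lambda\varphi(j)\leq2\sqrt j+r$ for all $j$. For any $n$, let $Y$ be the span of $d_1,\ldots,d_n$. The pair $(\ell_2^n,Y)$ is admissible by Lemma~\ref{lem.admissible}. Define $h\colon\{\pm1\}^n\to Y$ by
\[
h(x):=\lambda\sum_{i=1}^nx_id_i.
\]
Points that differ in $j$ coordinates are at distance $2\sqrt j$, so~\eqref{eq.signs} implies~\eqref{eq.coarse}. Let $S$ and $H$ be given by Lemma~\ref{lem.coarse}. With $x$ uniform on $\{\pm1\}^n$, the Rademacher coefficients of $H-Sh$ are
\[
w_i:=\EE[x_iH(x)]-\lambda Sd_i.
\]
Since $H$ is $2L$-Lipschitz, we have $\|\EE[x_iH(x)]\|\leq2L$, and so $\|w_i\|\geq1$. If $C$ is the cotype $q$ constant of $\tZ$, then $K$-convexity gives
\[
n^{1/q}\leq C\Big(\EE\Big\|\sum_ix_iw_i\Big\|^2\Big)^{1/2}\leq CK\max_x\|H(x)-Sh(x)\|\leq4CKLr.
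\]
Since $r$ does not depend on $n$, this is a contradiction.

It remains to prove the claim. Fix $m$, and expand a standard Gaussian vector in $\RR^{2^m}$ in the orthonormal Haar basis. This writes $\sum_{i\leq2^m}g_ie_i$ as a multiple of $\sum_{i\leq2^m}e_i$ plus $\xi_0+\cdots+\xi_{m-1}$, where all of the summands are independent and symmetric. Here
\[
\xi_k=2^{-(m-k)/2}\sum_Ig_I\Big(\sum_{i\in I_-}e_i-\sum_{i\in I_+}e_i\Big),
\]
where $I$ ranges over the $2^k$ dyadic intervals of length $2^{m-k}$, the sets $I_\pm$ are the halves of $I$, and the $g_I$ are independent standard Gaussians. Proposition~\ref{prop.ESA}(iii) lets us merge the coefficients within each half. Together with Jensen's inequality and~\eqref{eq.signs}, this gives
\[
\EE\|\xi_k\|=2^{(m-k)/2-1}\,\EE\Big\|\sum_{j\leq2^k}g_jd_j\Big\|\geq\tfrac18\,2^{(m-k)/2}\varphi(2^k).
\]
On the other hand, with constants that do not depend on $m$,
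\[
\begin{aligned}
\Big(\sum_k(\EE\|\xi_k\|)^q\Big)^{1/q}
&\leq\EE\Big(\sum_k\|\xi_k\|^q\Big)^{1/q}&&\text{(Jensen)}\\
&\leq C_1\Big(\EE\Big\|\sum_k\xi_k\Big\|^2\Big)^{1/2}&&\text{(cotype $q$ and symmetry)}\\
&\leq C_1\Big(\EE\Big\|\sum_{i\leq2^m}g_ie_i\Big\|^2\Big)^{1/2}&&\text{(Jensen)}\\
&\leq C_2\,2^{m/2}&&\text{(type $2$).}
\end{aligned}
\]
Dividing by $2^{m/2}$ and letting $m\to\infty$, we get $\sum_k(2^{-k/2}\varphi(2^k))^q<\infty$. The claim follows since $\varphi$ is nondecreasing.
\end{proof}

\subsection{Cotype 2}

In this section, we take a linear map that nearly attains the cotype $2$ constant in a given dimension, and we modify it by a proximal map in the sense of Moreau~\cite{Moreau}. The modified map is H\"older with a constant that does not depend on the dimension. Define
\[
C_n:=\sup\big\{\pi_2(u)\ :\ u\colon\ell_2^n\to Z\text{ linear},\ \ell(u)=1\big\},
\]
which is at most $\sqrt n$. The following lemma explains why we choose a nearly extremal map: no map into the larger space $\tZ$ can do better.

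\begin{lemma}\label{lem.Cn}
Every linear map $w\colon\ell_2^n\to\tZ$ satisfies $\pi_2(w)\leq C_n\ell(w)$.
\end{lemma}

\begin{proof}
By finite representability, we may assume $w$ takes values in $L_2(Z)$. Write $(wx)(\omega)=w_\omega x$ with $w_\omega\colon\ell_2^n\to Z$ linear. If $\sum_j\langle x_j,y\rangle^2\leq|y|^2$ for all $y$, then
\[
\sum_j\|wx_j\|^2=\int\sum_j\|w_\omega x_j\|^2\,d\omega\leq C_n^2\int\ell(w_\omega)^2\,d\omega=C_n^2\,\ell(w)^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop.cotype}
We have $\sup_nC_n<\infty$. In particular, $Z$ has cotype $2$.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop.super} and~\ref{prop.renorm}, there is an equivalent norm $\|\cdot\|_\circ\geq\|\cdot\|$ on $Z$, along with $p\geq2$ and $c>0$, such that
\begin{equation}\label{eq.convex}
2\Big\|\frac{a+b}2\Big\|_\circ^p+2c\|a-b\|_\circ^p\leq\|a\|_\circ^p+\|b\|_\circ^p\qquad\forall a,b\in Z.
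\end{equation}
By Kahane's inequality for Gaussian vectors, there is $s>0$, independent of $n$, such that $\EE\|ug\|_\circ^p\leq s/4$ whenever $\ell(u)=1$. Put $\theta:=2/p$ and $B:=(s/4c)^{1/p}$.

Fix $u\colon\ell_2^n\to Z$ with $\ell(u)=1$ and $T:=\pi_2(u)\geq C_n/2$. Pietsch's domination theorem gives a positive semidefinite matrix $A_0$ with $\|A_0\|_{\HS}\leq1$ and $\|ux\|\leq T|A_0x|$. Then $A:=(A_0^2+I/n)^{1/2}$ is invertible and satisfies
\begin{equation}\label{eq.pietsch}
\|A\|_{\HS}\leq2,\qquad\|ux\|\leq T|Ax|\quad\forall x.
\end{equation}
Conversely, any linear map $w$ with $\|wx\|\leq|A'x|$ for all $x$ satisfies $\pi_2(w)\leq\|A'\|_{\HS}$. Let $P(x)$ be the unique minimizer of the strictly convex coercive function
\[
\Phi_x(t):=\|ut\|_\circ^p+s|A(x-t)|^2.
\]
We claim that
\begin{itemize}
\item[(i)] $P$ is Lipschitz and $\|uP(x)-uP(x')\|\leq B|Ax-Ax'|^\theta$ for all $x,x'$, and
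\item[(ii)] $\pi_2(u\circ\lin P)\geq T/2$.
\end{itemize}

We first use the claims to bound $T$. Put $r:=1/T$ and $\lambda:=r^{1-\theta}/B$. Since $t^\theta\leq r^{\theta-1}(t+r)$ for $t\geq0$, claim (i) shows that
\[
h(Ax):=\lambda\,uP(x)
\]
satisfies~\eqref{eq.coarse} on all of $\ell_2^n$. The pair $(\ell_2^n,u\ell_2^n)$ is admissible, so Lemma~\ref{lem.coarse} provides $S$ and $H$. Put
\[
\Psi_1:=H\circ A,\qquad\Psi_2:=\Psi_1-\lambda SuP.
\]
Since $\lin(\Psi_1)x$ is the derivative of $t\mapsto\EE\Psi_1(g+tx)$ at $0$, we have $\|\lin(\Psi_1)x\|\leq2L|Ax|$. Hence $\pi_2(\lin\Psi_1)\leq4L$. Also, $\|\Psi_2\|\leq4Lr$ everywhere. Therefore
\[
\begin{aligned}
\frac{T^\theta}{2B}=\frac{\lambda T}{2}
&\leq\pi_2(\lambda Su\circ\lin P)&&\text{(claim (ii) and $\|Sy\|\geq\|y\|$)}\\
&\leq\pi_2(\lin\Psi_1)+\pi_2(\lin\Psi_2)&&\text{(triangle inequality)}\\
&\leq4L+C_nK\cdot4Lr&&\text{(Lemma~\ref{lem.Cn} and~\eqref{eq.K})}\\
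&\leq12KL&&\text{($C_n\leq2T$ and $r=1/T$).}
\end{aligned}
\]
Thus $C_n\leq2(24BKL)^{1/\theta}$ for every $n$. Since every linear map $u$ satisfies $(\sum_i\|ue_i\|^2)^{1/2}\leq\pi_2(u)$, where $(e_i)$ is the standard basis of $\ell_2^n$, it follows that $Z$ has Gaussian cotype $2$. This is equivalent to cotype $2$ by Proposition~\ref{prop.kwapien}.

For (i), put $t:=P(x)$, $t':=P(x')$, $\bar t:=(t+t')/2$, and $\Delta:=A(t-t')/2$. Minimality gives $\Phi_x(t)+\Phi_{x'}(t')\leq\Phi_x(\bar t)+\Phi_{x'}(\bar t)$. Combining this with~\eqref{eq.convex} yields
\[
\begin{aligned}
\frac{2c}{s}\|ut-ut'\|_\circ^p
&\leq|A(x-\bar t)|^2+|A(x'-\bar t)|^2-|A(x-t)|^2-|A(x'-t')|^2\\
&=2\langle Ax-Ax',\Delta\rangle-2|\Delta|^2\\
&\leq\tfrac12|Ax-Ax'|^2.
\end{aligned}
\]
This is the H\"older bound. The middle line is nonnegative, so $|\Delta|\leq|Ax-Ax'|$ and $P$ is Lipschitz.

For (ii), the inequality $\Phi_x(P(x))\leq\Phi_x(x)$ gives $s|A(x-P(x))|^2\leq\|ux\|_\circ^p$. By Bessel's inequality and our choice of $s$,
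\[
\|A(I-\lin P)\|_{\HS}^2\leq\EE|A(g-P(g))|^2\leq\tfrac14.
\]
Then~\eqref{eq.pietsch} gives $\pi_2(u\circ(I-\lin P))\leq T/2$, and (ii) follows from the triangle inequality.
\end{proof}

Theorem~\ref{thm.core} now follows from Propositions~\ref{prop.type}, \ref{prop.cotype}, and~\ref{prop.kwapien}.

\section{Proofs of the main theorems}\label{sec.applications}

\subsection{Unions}

\begin{proof}[Proof of Theorem~\ref{thm.union}]
For (a)$\Rightarrow$(b), the Hilbertian case follows from~\eqref{eq.MM}. If $Z$ has no finite cotype, then $c_Z(M)=1$ for every finite $M$, by Proposition~\ref{prop.MP} and the fact that $M$ embeds isometrically into $\ell_\infty^{|M|}$. The implication (b)$\Rightarrow$(c) holds since $L_2(Z)$ contains $Z$. Finally, (c)$\Rightarrow$(a) follows from Proposition~\ref{prop.reduction} and Theorem~\ref{thm.core}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.l1}]
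We may assume $\varepsilon\leq1$. For each $n$, form the sheared glued space $X(h_n)$ with parameter $\varepsilon/3$. By Lemma~\ref{lem.admissible}, we may take $W$ to be isometric to a subspace of $\ell_1$. In each $X(h_n)$, choose an increasing sequence of finite sets with dense union, and list all of these sets as $M_1,M_2,\ldots$. By Theorem~\ref{thm.shear}(a), we have $M_j=A_j\cup B_j$ with $c_{\ell_1}(A_j),c_{\ell_1}(B_j)\leq1+\varepsilon/3$.

Fix a small $\eta>0$, and choose real numbers $R_j$ with
\[
R_j-R_{j-1}\geq1+\eta^{-1}\max_{i\leq j}\operatorname{diam}M_i.
\]
Let $M$ be the disjoint union of the $M_j$, with points of $M_i$ and $M_j$ at distance $|R_i-R_j|$ when $i\neq j$. This is a locally finite metric space, and it is the union of $A:=\bigsqcup_jA_j$ and $B:=\bigsqcup_jB_j$.

Fix a unit vector $e\in\ell_1$. Embed each nonempty $A_j$ by a noncontracting $(1+\varepsilon/2)$-Lipschitz map whose image contains $R_je$. Distances between different blocks then change by a factor in $[1-3\eta,1+3\eta]$. For small $\eta$, this gives $c_{\ell_1}(A)\leq1+\varepsilon$, and likewise for $B$.

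Now suppose $c_Z(M)=D<\infty$ for some $Z$ of finite cotype. By density, every finite subset of every $X(h_n)$ has $Z$-distortion at most $D$. By Theorem~\ref{thm.shear}(b), every $h_n$ has a $(4800D/\varepsilon)$-outer extension in $\tZ$. This contradicts Lemma~\ref{lem.l1}.
\end{proof}

\subsection{Extensions}

\begin{proof}[Proof of Theorem~\ref{thm.kirszbraun}]
For (a)$\Rightarrow$(b), the Hilbertian case is Kirszbraun's theorem. If $Z$ is an $\mathcal L_\infty$ space, then the image of $N$ lies in a subspace that is uniformly isomorphic to some $\ell_\infty^m$, and we extend each coordinate separately.

For (b)$\Rightarrow$(a), if $Z$ has finite cotype, apply Proposition~\ref{prop.reduction} and Theorem~\ref{thm.core}. Otherwise, let $E\subseteq Z$ be a finite-dimensional subspace, and choose a linear map $\iota\colon E\to\ell_\infty^m$ with $\|e\|\leq\|\iota e\|\leq2\|e\|$. By Proposition~\ref{prop.MP}, the space $\ell_\infty^m$ is $2$-isomorphic to a subspace of $Z$. Thus (b) and weak$^*$ compactness extend $\iota^{-1}\colon\iota E\to Z$ to a $2L_0$-Lipschitz map $\ell_\infty^m\to Z^{**}$.

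Since $Z^{**}$ is $1$-complemented in its bidual, Proposition~\ref{prop.linearization} lets us take this extension to be linear. Local reflexivity then gives a linear map $R\colon\ell_\infty^m\to Z$ with $\|R\|\leq3L_0$ and $R\iota e=e$ for all $e\in E$. We conclude by Proposition~\ref{prop.LR}.
\end{proof}

\section{Discussion}

\subsection{Further consequences}

Two of our obstructions have one-sided forms, which can be read as partial converses to Ball's extension theorem~\cite{Ball}.

\begin{enumerate}
\item If Lipschitz maps from subsets of $Z$ into $\ell_2$ extend with bounded loss, then $Z$ has type $2$. Indeed, Lemma~\ref{lem.l1} with $\mathcal Z=\ell_2$ shows that $Z$ is $K$-convex. The net argument of Lemma~\ref{lem.coarse} gives the conclusion of Lemma~\ref{lem.hilbert target} directly, and then the proof of Proposition~\ref{prop.type} applies.

\item If $Z$ is superreflexive and Lipschitz maps from subsets of $\ell_2$ into $Z$ extend with bounded loss, then $Z$ has cotype $2$. This is because the proof of Proposition~\ref{prop.cotype} only extends maps with Euclidean domain.
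\end{enumerate}

We also note that the space $M$ in Theorem~\ref{thm.l1} is tame in other respects. The square root of the $\ell_1$ metric is Hilbertian, so~\eqref{eq.MM} shows that $(M,\sqrt d)$ embeds bilipschitzly into $\ell_2$. In particular, $M$ is far from universal, in agreement with~\cite{KK}. Nevertheless, every Banach space that contains $M$ bilipschitzly contains all finite metric spaces almost isometrically.

\subsection{Open problems}

Our pieces embed with distortion $1+\varepsilon$, and our argument does not allow $\varepsilon=0$, since the shear is not an isometry. Does Theorem~\ref{thm.union} persist when both pieces are required to embed isometrically?

We have also made no attempt to control the number of points in our examples. For a given non-Hilbertian $Z$ of finite cotype, how quickly can the distortion of an $n$-point union grow?

Finally, is superreflexivity needed in the second statement above? That is, if $Z$ has finite cotype and Lipschitz maps from subsets of $\ell_2$ into $Z$ extend with bounded loss, must $Z$ have cotype $2$?

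\appendix

\section{Previous results in Banach space theory}\label{app.previous}

Let $x$ be uniform on $\{\pm1\}^n$. A Banach space $Z$ has \textbf{type $p$}, respectively \textbf{cotype $q$}, if there is $C$ such that all finite sequences in $Z$ satisfy
\[
\Big(\EE\Big\|\sum_ix_iz_i\Big\|^2\Big)^{1/2}\leq C\Big(\sum_i\|z_i\|^p\Big)^{1/p},
\quad\text{respectively}\quad
\Big(\sum_i\|z_i\|^q\Big)^{1/q}\leq C\Big(\EE\Big\|\sum_ix_iz_i\Big\|^2\Big)^{1/2}.
\]
It is \textbf{$K$-convex} if the projections onto the functions $\sum_ix_iz_i$ in $L_2(\{\pm1\}^n;Z)$ are bounded uniformly in $n$. By the central limit theorem, the same bound then holds for the Gaussian projections, as in~\eqref{eq.K}. We refer to~\cite{DJT} for summing norms, the theorems of Dvoretzky, Kahane, and Pietsch, and the principle of local reflexivity.

\begin{proposition}[\cite{MP}]\label{prop.MP}
A Banach space has no finite cotype if and only if it contains a $(1+\eta)$-isomorphic copy of $\ell_\infty^n$ for every $n$ and every $\eta>0$.
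\end{proposition}

\begin{proposition}[\cite{Kwapien,MP}]\label{prop.kwapien}
Type $2$ and cotype $2$ are equivalent to their Gaussian versions. A Banach space with both properties is isomorphic to a Hilbert space.
\end{proposition}

\begin{proposition}[\cite{Pisier82}; see also Chapters 13 and 19 of~\cite{DJT}]\label{prop.pisier}
For a Banach space $Z$, the following are equivalent: $Z$ is $K$-convex; $Z$ has type $p$ for some $p>1$; for some $k$, no subspace of $Z$ is $2$-isomorphic to $\ell_1^k$. In this case, there is $\Lambda<\infty$ such that for every $k$, there is $m$ for which every $m$-dimensional subspace of $Z$ contains a $k$-dimensional subspace that is the range of a projection on $Z$ of norm at most $\Lambda$.
\end{proposition}

\begin{proposition}[\cite{Lindenstrauss}; see Chapter 7 of~\cite{BL}]\label{prop.linearization}
Let $H\colon V\to Z$ be an $L$-Lipschitz map between Banach spaces whose restriction to a closed subspace $N$ is linear. Then there is a linear map $V\to Z^{**}$ of norm at most $L$ that agrees with $H$ on $N$.
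\end{proposition}

\begin{proposition}[Maurey; see Theorem 11.14 in~\cite{DJT}]\label{prop.maurey}
If $Z$ has cotype $q<\infty$ and $s>q$, then there is $C$ such that $\pi_s(R)\leq C\|R\|$ for every $m$ and every linear map $R\colon\ell_\infty^m\to Z$.
\end{proposition}

\begin{proposition}[\cite{BS75,BS76}; see also Section 2 of~\cite{OR17}]\label{prop.ESA}
If $Z$ is not superreflexive, then some Banach space that is finitely representable in $Z$ has a basis $(e_i)_{i\geq1}$ such that for finitely supported coefficient sequences, the norm $\|\sum_ia_ie_i\|$
\begin{itemize}
\item[(i)] is unchanged when zeros are inserted into or deleted from the sequence,
\item[(ii)] does not increase when two adjacent coefficients are replaced by their sum, and
\item[(iii)] is unchanged by that replacement when the two coefficients have the same sign.
\end{itemize}
\end{proposition}

\begin{proposition}[\cite{Pisier75}]\label{prop.renorm}
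Every superreflexive space has an equivalent norm that satisfies~\eqref{eq.convex} for some $p\in[2,\infty)$ and $c>0$.
\end{proposition}

\begin{proposition}[Theorem 4.3 in~\cite{LR}]\label{prop.LR}
Suppose there is $\lambda<\infty$ such that the inclusion of every finite-dimensional subspace $E\subseteq Z$ factors as $R\iota$ through some $\ell_\infty^m$ with $\|R\|\|\iota\|\leq\lambda$. Then $Z$ is an $\mathcal L_\infty$ space.
\end{proposition}

\begin{thebibliography}{99}

\bibitem{AMM}
I.\ Aharoni, B.\ Maurey, B.\ S.\ Mityagin,
Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces,
Israel J.\ Math.\ 52 (1985) 251--265.

\bibitem{Ball}
K.\ Ball,
Markov chains, Riesz transforms and Lipschitz maps,
Geom.\ Funct.\ Anal.\ 2 (1992) 137--172.

\bibitem{BL}
Y.\ Benyamini, J.\ Lindenstrauss,
Geometric nonlinear functional analysis, Vol.\ 1,
Amer.\ Math.\ Soc., 2000.

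\bibitem{BDMQV}
B.\ Blum-Smith, H.\ Derksen, D.\ G.\ Mixon, Y.\ Qaddura, B.\ Vose,
Estimating the Euclidean distortion of an orbit space,
arXiv:2506.04425.

\bibitem{BS75}
A.\ Brunel, L.\ Sucheston,
On $J$-convexity and some ergodic super-properties of Banach spaces,
Trans.\ Amer.\ Math.\ Soc.\ 204 (1975) 79--90.

\bibitem{BS76}
A.\ Brunel, L.\ Sucheston,
Equal signs additive sequences in Banach spaces,
J.\ Funct.\ Anal.\ 21 (1976) 286--304.

\bibitem{CP}
J.\ M.\ F.\ Castillo, A.\ Plichko,
Banach spaces in various positions,
J.\ Funct.\ Anal.\ 259 (2010) 2098--2138.

\bibitem{CMMV}
D.\ Chakarov, S.\ Mahabadi, Y.\ Makarychev, A.\ Vakilian,
Bourgain's theorem for a union of Euclidean metric spaces,
arXiv:2611.08546.

\bibitem{DJT}
J.\ Diestel, H.\ Jarchow, A.\ Tonge,
Absolutely summing operators,
Cambridge Univ.\ Press, 1995.

\bibitem{GNS}
O.\ Giladi, A.\ Naor, G.\ Schechtman,
Bourgain's discretization theorem,
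Ann.\ Fac.\ Sci.\ Toulouse Math.\ 21 (2012) 817--837.

\bibitem{Heinrich}
S.\ Heinrich,
Ultraproducts in Banach space theory,
J.\ Reine Angew.\ Math.\ 313 (1980) 72--104.

\bibitem{JL}
W.\ B.\ Johnson, J.\ Lindenstrauss,
Extensions of Lipschitz mappings into a Hilbert space,
Contemp.\ Math.\ 26 (1984) 189--206.

\bibitem{JLS}
W.\ B.\ Johnson, J.\ Lindenstrauss, G.\ Schechtman,
Extensions of Lipschitz maps into Banach spaces,
Israel J.\ Math.\ 54 (1986) 129--138.

\bibitem{KK}
M.\ Karamanlis, C.\ Kravaris,
Metric embeddings of cubes into dense subsets of cubes,
arXiv:2603.04644.

\bibitem{Kirszbraun}
M.\ D.\ Kirszbraun,
\"Uber die zusammenziehende und Lipschitzsche Transformationen,
Fund.\ Math.\ 22 (1934) 77--108.

\bibitem{Kwapien}
S.\ Kwapie\'n,
Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients,
Studia Math.\ 44 (1972) 583--595.

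\bibitem{Lindenstrauss}
J.\ Lindenstrauss,
On nonlinear projections in Banach spaces,
Michigan Math.\ J.\ 11 (1964) 263--287.

\bibitem{LR}
J.\ Lindenstrauss, H.\ P.\ Rosenthal,
The $\mathcal L_p$ spaces,
Israel J.\ Math.\ 7 (1969) 325--349.

\bibitem{MM}
K.\ Makarychev, Y.\ Makarychev,
A union of Euclidean metric spaces is Euclidean,
Discrete Anal.\ (2016), Paper No.\ 14.

\bibitem{MP}
B.\ Maurey, G.\ Pisier,
S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach,
Studia Math.\ 58 (1976) 45--90.

\bibitem{MN}
M.\ Mendel, A.\ Naor,
Ultrametric skeletons,
Proc.\ Natl.\ Acad.\ Sci.\ USA 110 (2013) 19256--19262.

\bibitem{Moreau}
J.-J.\ Moreau,
Proximit\'e et dualit\'e dans un espace hilbertien,
Bull.\ Soc.\ Math.\ France 93 (1965) 273--299.

\bibitem{Naor}
A.\ Naor,
A phase transition phenomenon between the isometric and isomorphic extension problems for H\"older functions between $L_p$ spaces,
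Mathematika 48 (2001) 253--271.

\bibitem{NPSS}
A.\ Naor, Y.\ Peres, O.\ Schramm, S.\ Sheffield,
Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces,
Duke Math.\ J.\ 134 (2006) 165--197.

\bibitem{NR}
A.\ Naor, Y.\ Rabani,
On Lipschitz extension from finite subsets,
Israel J.\ Math.\ 219 (2017) 115--161.

\bibitem{OpenAI}
OpenAI,
Metric Markov cotype two of $\ell_1$,
preprint (2026), \url{github.com/openai/math}.

\bibitem{OR17}
M.\ I.\ Ostrovskii, B.\ Randrianantoanina,
A new approach to low-distortion embeddings of finite metric spaces into non-superreflexive Banach spaces,
J.\ Funct.\ Anal.\ 273 (2017) 598--651.

\bibitem{OR22}
M.\ I.\ Ostrovskii, B.\ Randrianantoanina,
On $L_1$-embeddability of unions of $L_1$-embeddable metric spaces and of twisted unions of hypercubes,
Anal.\ Geom.\ Metr.\ Spaces 10 (2022) 313--329.

\bibitem{Pisier75}
G.\ Pisier,
Martingales with values in uniformly convex spaces,
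Israel J.\ Math.\ 20 (1975) 326--350.

\bibitem{Pisier82}
G.\ Pisier,
Holomorphic semi-groups and the geometry of Banach spaces,
Ann.\ of Math.\ 115 (1982) 375--392.

\bibitem{Pisier88}
G.\ Pisier,
Weak Hilbert spaces,
Proc.\ London Math.\ Soc.\ 56 (1988) 547--579.

\end{thebibliography}
\end{document}
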